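\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}

\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bG}{{\partial\Gamma}}
\newcommand{\dbG}{{\partial^{2}\Gamma}}
\newcommand{\acts}{\curvearrowright}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\gp}[2]{\langle #1\mid #2\rangle}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\dep}{\operatorname{dep}}
\newcommand{\law}{\operatorname{law}}
\newcommand{\prt}{\operatorname{par}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setup}[theorem]{Setup}
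\numberwithin{equation}{section}

\begin{document}

\title[Bernoulli property and closed geodesics]
{The Bernoulli property and the prime geodesic theorem for metrics on hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a non-elementary hyperbolic group with an invariant, proper, roughly geodesic hyperbolic metric.
Bader and Furman associated to these data an ergodic flow, and conjectured that it is relatively mixing over a rotation.
We show that it is a Bernoulli flow, or the product of a Bernoulli flow with a rotation.
We also find the exact asymptotic number of conjugacy classes of bounded translation length, with no regularity assumption on the metric.
It follows that the flow fails to be mixing precisely when a set of conjugacy classes of density one has lengths in a discrete subgroup of $\bbR$.
This can happen when the length spectrum is non-arithmetic.
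\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

For the geodesic flow of a closed negatively curved manifold, taken with its Bowen--Margulis measure, much more than ergodicity is known.
The flow is Bernoulli \cite{OW,Rat}, and the number of closed geodesics of length at most $L$ is asymptotic to $e^{\delta L}/\delta L$, where $\delta$ is the entropy \cite{Mar}.
Both facts extend to compact locally CAT$(-1)$ spaces, unless all the lengths lie in a discrete subgroup of $\bbR$ \cite{Rob,CLT}.

Bader and Furman \cite{BF} constructed a measurable analogue of this flow for a hyperbolic group with a coarse geometry, and proved that it is ergodic.
In this paper we determine their flow up to isomorphism and count its closed geodesics.
We work in their framework and add no hypothesis.

\begin{setup}\label{setup}\hfill{}\\
Throughout, $\Gamma$ is a non-elementary hyperbolic group whose action on the boundary $\bG$ is faithful.
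It acts isometrically, properly and cocompactly on a Gromov hyperbolic space $(M,d)$ which is roughly geodesic (quasi-convex, in the terminology of \cite{BF}).
We fix $o\in M$ and put
\[
|g|=d(o,go),\qquad \ell(g)=\lim_{n\to\infty}\frac{|g^n|}{n},\qquad
\delta=\lim_{r\to\infty}\frac1r\log\#\{g:|g|\le r\}.
\]
We write $[d]$ for the class, modulo bounded functions, of the pseudo-metric induced on $\Gamma$.
\end{setup}

Let $\nu$ be a Patterson--Sullivan measure on $\bG$, and let $\dbG$ be the space of pairs of distinct boundary points.
The class of $\nu\times\nu$ contains an invariant Radon measure $m$, and the Radon--Nikodym cocycle of $\nu$ lifts the $\Gamma$-action to $\dbG\times\bbR$.
The quotient $X=(\dbG\times\bbR)/\Gamma$ carries a probability measure $\mu$, which is preserved by the translation flow $\phi^\bbR$.
This is the \textbf{measured geodesic flow} of $[d]$; the construction is recalled in \S\ref{sec:measures}.
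The Mackey range $Z$ of the Radon--Nikodym cocycle is a factor of $X$.

The double ergodicity theorem of \cite{BF} says that $X$ is ergodic, and \cite[Corollary 1.12]{BF} adds that $X\to Z$ is relatively weakly mixing.
It is conjectured there (see also \cite[Remark 7.1]{BF}) that $Z$ is a rotation or a point and that $X\to Z$ is relatively mixing.
Our first theorem contains this conjecture.
We denote by $B_\delta$ the Bernoulli flow of entropy $\delta$.

\begin{theorem}[Bernoulli Dichotomy]\label{T:Bernoulli}\hfill{}\\
There is a number $a\ge0$, the \textbf{period} of $[d]$, for which the following holds.
\begin{itemize}
\item[(a)] If $a=0$, then $Z$ is a point and $X$ is isomorphic to $B_\delta$.
\item[(b)] If $a>0$, then $Z$ is the rotation flow on $\bbR/a\bbZ$, and $X\to Z$ is isomorphic to the projection $B_\delta\times Z\to Z$.
\end{itemize}
In particular, $(\delta,a)$ is a complete isomorphism invariant of $X$.
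\end{theorem}

An ergodic probability measure preserving (p.m.p.) action of $\Gamma$ on a standard space $(\Omega,\omega)$ gives an \textbf{induced flow} $X_\Omega=(\dbG\times\bbR\times\Omega)/\Gamma$, which is ergodic by \cite[Corollary 1.14]{BF}.
Let $Z_\Omega$ be the Mackey range of the Radon--Nikodym cocycle of $\Gamma\acts\bG\times\Omega$.

\begin{theorem}[Induced Flows]\label{T:K}\hfill{}\\
For every ergodic p.m.p.\ action $\Gamma\acts\Omega$ the map $X_\Omega\to Z_\Omega$ is relatively mixing. More precisely:
\begin{itemize}
\item[(a)] If $a=0$, then $Z_\Omega$ is a point and $X_\Omega$ is a K-flow.
\item[(b)] If $a>0$, then $Z_\Omega=\bbR/a_\Omega\bbZ$ with $a_\Omega\in\{a,2a\}$, and $X_\Omega$ is the suspension of a K-automorphism with constant roof $a_\Omega$.
There is a character $\prt:\Gamma\to\{\pm1\}$, independent of $\Omega$, such that $a_\Omega=2a$ if and only if $\prt$ is non-trivial and is an eigenvalue of $\Gamma\acts L^2(\Omega)$.
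\end{itemize}
\end{theorem}

Here K cannot be replaced by Bernoulli, even in constant curvature \cite{FW}.
The theorem determines the stable type of the boundary action, in the sense of \cite{Bow}.

\begin{cor}[Stable Type]\label{C:type}\hfill{}\\
The action $\Gamma\acts(\bG,\nu)$ has type ${\rm III}_q$ with $q=e^{-\delta a}$.
Its stable type is ${\rm III}_{q^2}$ if $a>0$ and $\prt$ is non-trivial, and is ${\rm III}_q$ otherwise.
\end{cor}

It remains to read the period from the geometry.
By a \textbf{closed geodesic} we mean a conjugacy class $[g]$ of elements of infinite order.
Let $\cC(L)$ be the set of closed geodesics with $\ell(g)\le L$.
The \textbf{density} of a set of closed geodesics is the limit, as $L\to\infty$, of its proportion in $\cC(L)$.

\begin{theorem}[Prime Geodesic Theorem]\label{T:PGT}\hfill{}
\begin{itemize}
\item[(a)] If $a=0$, then
\[
\#\cC(L)\sim\frac{e^{\delta L}}{\delta L}\qquad(L\to\infty).
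\]
\item[(b)] If $a>0$, then the closed geodesics with $\ell(g)\in a\bbZ$ have density one, and
\[
\#\{[g]:\ell(g)=na\}\sim\frac{e^{\delta an}}{n},\qquad
\#\cC(L)\sim\frac{a\,e^{\delta a\lfloor L/a\rfloor}}{(1-e^{-\delta a})L}.
\]
\end{itemize}
The same asymptotics hold for the classes which are not proper powers.
\end{theorem}

\begin{cor}[Mixing Criterion]\label{C:criterion}\hfill{}\\
The following are equivalent:
\begin{itemize}
\item[(a)] $X$ is weakly mixing;
\item[(b)] $X$ is Bernoulli;
\item[(c)] every induced flow $X_\Omega$ is a K-flow;
\item[(d)] $\Gamma\acts(\bG,\nu)$ has type ${\rm III}_1$;
\item[(e)] $\#\cC(L)\sim e^{\delta L}/\delta L$;
\item[(f)] for every $c>0$, the closed geodesics with $\ell(g)\in c\bbZ$ have density zero.
\end{itemize}
When they fail, $a$ is the largest $c$ for which the density in {\rm(f)} is one.
In particular, every word metric has a positive rational period.
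\end{cor}

Thus an arithmetic length spectrum rules out mixing, as in the classical case.
The converse is false, so that densities cannot be avoided in (f).

\begin{prop}[Failure of the Classical Criterion]\label{P:example}\hfill{}\\
The free group of rank two has a metric as in Setup~\ref{setup} whose translation lengths generate a dense subgroup of $\bbR$, and whose measured geodesic flow is not weakly mixing.
\end{prop}

\subsection*{Organization of this paper}
Sections \ref{sec:ergodic} and \ref{sec:geometry} collect preliminaries from ergodic theory and from geometry.
Section~\ref{sec:measures} recalls the flow and defines the period by means of a measurable cross-ratio.
The Mackey ranges are computed in Section~\ref{sec:mackey}.
Theorems \ref{T:Bernoulli} and \ref{T:K} are proved in Section~\ref{sec:bernoulli}, and Theorem~\ref{T:PGT} in Section~\ref{sec:closed}.
Section~\ref{sec:last} contains the proofs of Corollary~\ref{C:criterion} and Proposition~\ref{P:example}.

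\subsection*{Some remarks}
That $Z$ and $Z_\Omega$ are points or circles follows from a theorem of Bowen \cite{Bow}, together with the ergodicity proved in \cite{BF}.
We reprove this in \S\ref{sec:mackey}, because we need to identify the circles.

The other conclusions were known in settings where the Busemann cocycle is continuous.
See Babillot \cite{Bab} and Roblin \cite{Rob} for negative curvature, Constantine--Lafont--Thompson \cite{CLT} for the Bernoulli property of CAT$(-1)$ spaces and Anosov representations, Sambarino \cite{Sam} and Blayac--Canary--Zhu--Zimmer \cite{BCZZ} for counting, and Cantrell \cite{Can} for weak mixing and orbit counting for strongly hyperbolic metrics.
Carrasco and Rodriguez Hertz \cite{CRH} obtain the Bernoulli property for equilibrium states of quasimorphisms; there the potential is irregular, but the time parametrization is not.
Kupffer, Mj and Mukherjee \cite{KMM} prove mixing for a different flow, built from random walks.
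For general word metrics and geodesic spaces, the number of closed geodesics was known up to multiplicative constants, by Coornaert--Knieper \cite{CK}, Antol\'in--Ciobanu \cite{AC} and Gekhtman--Yang \cite{GY}.

Several of our tools are classical.
We use the Hopf argument for measurable functions as in Coud\`ene \cite{Cou}, the cross-ratio as in \cite{Bab}, the passage from K to Bernoulli of Ornstein--Weiss \cite{OW}, and the passage from mixing to counting of Margulis and Roblin.
The main new difficulty is in the last of these.
Our cocycle is defined only almost everywhere, the closed geodesics form a null set, and the cocycle sees their lengths only up to a bounded error.
Lemma~\ref{L:length} bounds this error by the essential extrema of a cross-ratio.
Double ergodicity then allows us to compute the counting constant at the places where the bound is sharp.
(Extremal values of a density play a similar role in Bradley's theorem on $\psi$-mixing \cite{Bra}.)
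The method gives no error term.

\section{Ergodic theoretical preliminaries}\label{sec:ergodic}

\subsection{The Pinsker algebra}\hfill{}\\
Let $T$ be an automorphism of a standard probability space and $\alpha$ a finite partition.
We write $\alpha(x)$ for the atom containing $x$, and put
\[
\alpha_N^-(x)=\big(\alpha(T^{-n}x)\big)_{n\ge N},\qquad
\alpha_n^+(x)=\big(\alpha(T^{i}x)\big)_{0\le i<n}.
\]
The \textbf{tail} of $\alpha$ is the intersection of the $\sigma$-algebras generated by the $\alpha_N^-$.
The Pinsker algebra of $T$ is its largest factor of zero entropy; it is also the Pinsker algebra of $T^2$.
One calls $T$ a K-automorphism if this algebra is trivial.
A K-flow is a flow whose time-one map is a K-automorphism.
Both are mixing.

\begin{theorem}[Rokhlin--Sinai \cite{RS}, see {\cite[Chapter 18]{Gla}}]\label{T:RS}\hfill{}\\
If finite partitions $\alpha_k$ increase to the full $\sigma$-algebra, then their tails generate the Pinsker algebra.
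\end{theorem}

\subsection{Very weak Bernoulli partitions}\hfill{}\\
For two probability measures on words of length $n$, let $\bar d$ be the least expected proportion of disagreeing letters over all couplings.
It is a metric, bounded by the total variation distance.
A partition $\alpha$ is \textbf{very weak Bernoulli} if for every $\epsilon>0$ there is $N$ such that, for all large $n$,
\[
\mathbb E\ \bar d\big(\law(\alpha_n^+\mid\alpha_N^-),\,\law(\alpha_n^+)\big)<\epsilon .
\]
This agrees with the usual definition, since a gap of length $N$ costs at most $N/n$.

\begin{theorem}[Ornstein \cite{Orn}]\label{T:Orn}\hfill{}
\begin{itemize}
\item[(a)] If $T$ is ergodic and very weak Bernoulli partitions increase to the full $\sigma$-algebra, then $T$ is Bernoulli.
\item[(b)] Bernoulli automorphisms of equal entropy are isomorphic.
\item[(c)] For $0<h<\infty$ there is a flow $B_h$, unique up to isomorphism, whose time-one map is Bernoulli of entropy $h$.
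For $t>0$ its time-$t$ map is Bernoulli of entropy $th$.
\end{itemize}
\end{theorem}

For random variables $A,B$, let $\dep(A,B)$ be the total variation distance between their joint law and the product of their laws.
It equals the expected distance between $\law(B\mid A)$ and $\law(B)$, and it does not increase when $B$ is replaced by a function of $B$.
It changes by at most $3\epsilon$ if the underlying measure is changed by $\epsilon$ in total variation, or if $A$ is changed on a set of measure $\epsilon$.
If $A$ and $B'$ are conditionally independent given $B$, then $\dep(A,(B,B'))=\dep(A,B)$.

\section{Geometrical preliminaries}\label{sec:geometry}

\subsection{The almost cocycle}\hfill{}\\
We write $\gp{\cdot}{\cdot}$ for the Gromov product based at $o$, and fix a visual metric $d_\partial(\xi,\eta)=e^{-\kappa\gp{\xi}{\eta}+O(1)}$ on $\bG$.
Fix also a function $\sigma:\Gamma\times\bG\to\bbR$ with
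\begin{equation}\label{e:sigma}
\sigma(g,\xi)=2\gp{g^{-1}o}{\xi}-|g|+O(1).
\end{equation}
The right hand side has local oscillation $O(1)$ in $\xi$.
Using partitions of unity, we take each $\sigma(g,\cdot)$ to be \emph{continuous}.
Up to $O(1)$, $\sigma(g,\xi)$ is the limit of $d(o,x)-d(g^{-1}o,x)$ as $x\to\xi$. Therefore
\begin{align}
\sigma(gh,\xi)&=\sigma(g,h\xi)+\sigma(h,\xi)+O(1),\label{e:almost}\\
2\gp{g\xi}{g\eta}&=2\gp{\xi}{\eta}-\sigma(g,\xi)-\sigma(g,\eta)+O(1).\label{e:mean}
\end{align}
An element $g$ of infinite order has a repelling fixed point $g^-$ and an attracting one $g^+$, and $\ell(g)>0$.
We put $z_g=(g^-,g^+)\in\dbG$.
For $\eta\ne g^-$, equation \eqref{e:sigma} gives
\begin{equation}\label{e:drift}
\sigma(g^n,\eta)/n\to-\ell(g)\qquad(n\to+\infty).
\end{equation}

\subsection{Contraction}\hfill{}\\
The following facts are standard; compare \cite[Lemma 3.5]{BF}.

\begin{lemma}\label{L:geom}\hfill{}\\
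Let $K\subset\dbG$ be compact and $z=(\xi,\eta)\in\dbG$. The implicit constants below depend only on $K$.
\begin{itemize}
\item[(a)] If $z,gz\in K$, then $\sigma(g,\xi)=-\sigma(g,\eta)+O(1)$ and $|g|=|\sigma(g,\eta)|+O(1)$.
If also $\sigma(g,\eta)\ge0$, then $\gp{g^{-1}o}{\eta}=|g|+O(1)$, and
\[
d_\partial(g\xi,g\xi')=O(e^{-\kappa|g|})\qquad\text{whenever }(\xi',\eta)\in K.
\]
If $\sigma(g,\eta)\le0$, the same holds with the two coordinates exchanged.
\item[(b)] For each $u\in\bbR$ there are $O(1)$ elements $g$ with $gz\in K$ and $\sigma(g,\eta)\in[u,u+1]$. The same holds for $\sigma(g,\xi)$.
\item[(c)] There are a compact $K_0\subset\dbG$ and a constant $C_0$ such that, for all $z$ and $u$, some $g$ satisfies $gz\in K_0$ and $|\sigma(g,\eta)-u|\le C_0$.
\item[(d)] If $g$ has infinite order, then $\sigma(g^n,g^+)=-n\ell(g)+O(1)$ for $n\in\bbZ$.
If $z_g\in K$, then $|g|=\ell(g)+O(1)$.
\end{itemize}
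\end{lemma}

\begin{proof}
(a) The Gromov product is bounded on $K$, so the first claim follows from \eqref{e:mean}.
With $u=\sigma(g,\eta)$ we get
\[
2\gp{g^{-1}o}{\eta}=|g|+u+O(1),\qquad 2\gp{g^{-1}o}{\xi}=|g|-u+O(1).
\]
By hyperbolicity the smaller of these is $O(1)$, so $|g|=|u|+O(1)$.
Let $u\ge0$; we may assume that $|g|$ is large.
Then $\gp{g^{-1}o}{\eta}=|g|+O(1)$, and hyperbolicity forces $\gp{g^{-1}o}{\xi'}=O(1)$.
Thus $\sigma(g,\xi)$ and $\sigma(g,\xi')$ are both $-|g|+O(1)$, and \eqref{e:mean} gives $\gp{g\xi}{g\xi'}\ge|g|-O(1)$.
The case $u\le0$ is symmetric.

(b) If $g,h$ are two such elements, then (a), applied to $hg^{-1}$ at $gz$, gives $|hg^{-1}|=O(1)$.

(c) Along a rough geodesic from $\xi$ to $\eta$, the Busemann function of $\eta$ takes every value, up to $O(1)$.
Choose $g^{-1}o$ at bounded distance from the appropriate point.
Then $\sigma(g,\eta)=u+O(1)$ and $\gp{g\xi}{g\eta}=O(1)$.

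(d) By \eqref{e:almost}, $\sigma(g^n,g^+)=n\sigma(g,g^+)+O(n)$, so $\sigma(g,g^+)=-\ell(g)+O(1)$ by \eqref{e:drift}.
Apply this to the positive powers of $g$, and use \eqref{e:almost} for the negative ones.
The last claim follows from (a).
\end{proof}

\section{Measure-theoretic constructions}\label{sec:measures}

\subsection{The measures}\hfill{}\\
A Patterson--Sullivan measure is a finite measure $\nu$ on $\bG$ whose Radon--Nikodym cocycle, defined by $\nu(gA)=\int_Ae^{\delta\rho(g,\xi)}\dd\nu(\xi)$, satisfies $\rho=\sigma+O(1)$.
Such measures exist, have full support and no atoms, and any two have bounded densities with respect to each other. Moreover
\begin{equation}\label{e:growth}
\nu\{\eta:\gp{\xi}{\eta}\ge r\}=O(e^{-\delta r}),\qquad \#\{g:|g|\le r\}=O(e^{\delta r});
\end{equation}
see \cite{Coo,BHM}.
We take the following from \cite{BF} (Proposition 4.3, Theorems 1.4, 1.6, 1.7 and Corollary 1.8), in our normalization.

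\begin{theorem}[Bader--Furman]\label{T:BF}\hfill{}
\begin{itemize}
\item[(a)] There is a $\Gamma$-invariant measure $m=e^{\delta F}\nu\times\nu$ on $\dbG$, with $F(\xi,\eta)=2\gp{\xi}{\eta}+O(1)$.
\item[(b)] For every ergodic p.m.p.\ action on $\Omega$, the action on $\dbG\times\Omega$ is ergodic.
\item[(c)] Every measurable equivariant map from $\bG$ to a separable metric space with an isometric $\Gamma$-action is essentially constant.
\item[(d)] The actions on $\bG$ and $\dbG$ are essentially free.
\end{itemize}
\end{theorem}

By (b), $m$ is unique up to a scalar, so $F$ is symmetric. The invariance of $m$ reads
\begin{equation}\label{e:F}
F(g\xi,g\eta)=F(\xi,\eta)-\rho(g,\xi)-\rho(g,\eta).
\end{equation}
We discard invariant null sets, so that these relations and the cocycle identity hold at all the points that we consider.

\subsection{The flow and its two time coordinates}\hfill{}\\
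Fix an ergodic p.m.p.\ action on $(\Omega,\omega)$; for a one-point space we omit $\Omega$ from the notation.
Let $\Gamma$ act on $\wt X_\Omega=\dbG\times\bbR\times\Omega$ by
\[
g(\xi,\eta,t,w)=(g\xi,\,g\eta,\,t-\rho(g,\eta),\,gw),
\]
and let $\phi^u$ add $u$ to $t$.
Replacing $t$ by $-t$ gives the action used in \cite[\S7]{BF}; our theorems are not affected by a reversal of time.
The action preserves $m\times\dd t\times\omega$.
By Lemma~\ref{L:geom}(b),(c) and freeness, $\wt X$ has a relatively compact fundamental domain.
As in \cite{BF}, we scale $m$ so that this domain has measure one.

The flow on $X_\Omega=\wt X_\Omega/\Gamma$ is ergodic by Theorem~\ref{T:BF}(b).
We identify functions on $X_\Omega$ with invariant functions on $\wt X_\Omega$.
The operator $P\varphi=\sum_g\varphi\circ g$ maps $L^1(\wt X_\Omega)$ onto $L^1(X_\Omega)$ and has norm one.

We shall also use the coordinate
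\[
s=t-F(\xi,\eta),\qquad\text{on which $g$ acts by}\qquad s\mapsto s+\rho(g,\xi).
\]
The flip $(\xi,\eta,s,t,w)\mapsto(\eta,\xi,-t,-s,w)$ commutes with $\Gamma$, preserves the measure and reverses the flow.
Let $\cZ^+_\Omega$ be the $\sigma$-algebra of $\Gamma$-invariant sets which depend only on $(\eta,t,w)$, and $\cZ^-_\Omega$ that of the invariant sets which depend only on $(\xi,s,w)$.
The Mackey range $Z_\Omega$ is the factor of $X_\Omega$ given by $\cZ^+_\Omega$.

Replacing $\nu$ by $e^{\delta v}\nu$, with $v$ bounded, replaces $F$ by $F-v(\xi)-v(\eta)$.
It changes $X_\Omega\to Z_\Omega$ only by the isomorphism $t\mapsto t-v(\eta)$.

\subsection{The cross-ratio and the period}\hfill{}\\
The measurable \textbf{cross-ratio}
\[
[\xi,\xi';\eta,\eta']=F(\xi,\eta)-F(\xi,\eta')+F(\xi',\eta')-F(\xi',\eta)
\]
does not depend on the choice of $\nu$.
Let $H$ be the closed subgroup of $\bbR$ generated by its essential range.
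This range is unbounded, as one sees by taking $\xi,\eta$ close to each other and far from $\xi',\eta'$.
Hence $H=\bbR$, or $H=b\bbZ$ with $b>0$.

\begin{lemma}\label{L:normal}\hfill{}\\
If $H=b\bbZ$, then $\nu$ can be chosen so that $F$ takes values in $H$.
For this choice $\prt(g)=e^{2\pi i\rho(g,\xi)/b}$ is essentially independent of $\xi$, and is a character $\Gamma\to\{\pm1\}$.
\end{lemma}

\begin{proof}
Fixing typical $\xi',\eta'$, we can write $F(\xi,\eta)\equiv v_1(\xi)+v_2(\eta)$ modulo $b$.
By symmetry $v_2-v_1$ is congruent to a constant $c$.
Let $v$ be $v_1+c/2$, reduced into $[0,b)$, and replace $\nu$ by $e^{\delta v}\nu$.
Now $F\in H$, and \eqref{e:F} gives $\rho(g,\xi)+\rho(g,\eta)\in H$ for almost every pair.
So $\rho(g,\cdot)$ is constant modulo $H$, and lies in $\frac12H$.
The cocycle identity shows that $\prt$ is a character.
\end{proof}

From now on $\nu$ is chosen in this way.
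If $H=\bbR$, we put $a=0$ and $\Lambda=\bbR$.
If $H=b\bbZ$, we put $a=b$ when $\prt$ is trivial and $a=b/2$ otherwise, and we let $\Lambda=a\bbZ$.
In all cases
\begin{equation}\label{e:Lambda}
F\text{ and }\rho\text{ take values in }\Lambda.
\end{equation}
We denote by $\lambda$ the Lebesgue measure if $a=0$, and $a$ times the counting measure on $\Lambda$ if $a>0$.

\section{The Mackey range via Hopf argument}\label{sec:mackey}

\begin{lemma}\label{L:Hopf}\hfill{}
\begin{itemize}
\item[(a)] Let $f=P(\varphi\otimes\psi)$, with $\varphi\in C_c(\dbG\times\bbR)$ a function of $(\xi,\eta,t)$ and $\psi$ a bounded function on $\Omega$.
If $x=(\xi,\eta,t,w)$ and $x'=(\xi',\eta,t,w)$, then $f(\phi^ux)-f(\phi^ux')\to0$ as $u\to+\infty$.
\item[(b)] Let $f\in L^1(X_\Omega)$. For almost every pair $x,x'$ with the same $(\xi,s,w)$, the quantity
\[
D_f(x,x')=\limsup_{L\to\infty}\frac1L\int_0^L|f(\phi^{-u}x)-f(\phi^{-u}x')|\dd u
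\]
is zero.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We have
\[
f(\phi^ux)=\sum_g\varphi\big(g\xi,g\eta,t+u-\rho(g,\eta)\big)\psi(gw),
\]
and the sum for $x'$ differs only in having $g\xi'$ for $g\xi$.
An element contributing to either sum has $\sigma(g,\eta)=u+O(1)$.
By Lemma~\ref{L:geom} there are $O(1)$ such elements, and each has $d_\partial(g\xi,g\xi')=O(e^{-\kappa u})$.
The claim follows from the uniform continuity of $\varphi$.

(b) By the flip, it suffices to treat forward averages for pairs as in (a).
The functions in (a) span a dense subspace of $L^1(X_\Omega)$.
If $f'$ lies in this subspace, then Birkhoff's theorem for $|f-f'|$, at $x$ and at $x'$, bounds the upper limit by $2\|f-f'\|_1$ for almost every pair.
Let $f'\to f$ along a sequence.
\end{proof}

\begin{prop}\label{P:mackey}\hfill{}\\
We have $\cZ^+_\Omega=\cZ^-_\Omega$.
If $a=0$, this $\sigma$-algebra is trivial.
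If $a>0$, then $Z_\Omega=\bbR/a_\Omega\bbZ$, with $a_\Omega$ as in Theorem~\ref{T:K}.
The factor map is $t\bmod a$ when $a_\Omega=a$.
When $a_\Omega=2a$, it is given by $e^{\pi it/a}\varphi(w)$, where $\varphi:\Omega\to\{\pm1\}$ is a $\prt$-eigenfunction.
\end{prop}

\begin{proof}
We first show that $H$ acts trivially on $Z_\Omega$.
Let $f=f(\eta,t,w)$ be bounded, $\Gamma$-invariant and uniformly Lipschitz in $t$.
By convolution in $t$, such functions are dense in $L^1(Z_\Omega)$.
Birkhoff's theorem, applied for rational $r$, and the Lipschitz condition show that for almost every $x$
\begin{equation}\label{e:Dr}
D_f(x,\phi^rx)=\|f-f\circ\phi^r\|_1\qquad\text{for all }r\in\bbR.
\end{equation}
Take a typical tuple $(\xi,\xi',\eta,\eta',t,w)$, and put $c=[\xi,\xi';\eta,\eta']$ and $t'=t-F(\xi,\eta)+F(\xi,\eta')$.
Suppressing $w$, consider
\begin{gather*}
x_0=(\xi,\eta,t),\qquad x_1=(\xi,\eta',t'),\qquad x_2=(\xi',\eta',t'),\\
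x_3=(\xi',\eta,t-c),\qquad x_4=(\xi,\eta,t-c).
\end{gather*}
The points $x_0,x_1$ have the same first coordinate and the same $s$, and so do $x_2,x_3$.
By Lemma~\ref{L:Hopf}(b), $D_f$ vanishes on these two pairs.
It vanishes on $(x_1,x_2)$ and $(x_3,x_4)$ because $f$ does not depend on the first coordinate.
The triangle inequality gives $D_f(x_0,\phi^{-c}x_0)=0$.
By \eqref{e:Dr}, almost every value of the cross-ratio lies in the closed group $\{r:f\circ\phi^r=f\}$.
Hence so does $H$.

If $H=\bbR$, ergodicity shows that $\cZ_\Omega^+$ is trivial, and so is $\cZ^-_\Omega$ by the flip.
Let $H=b\bbZ$.
An ergodic action of the compact group $\bbR/H$ is transitive, so $Z_\Omega=\bbR/\Lambda_\Omega$ with $\Lambda_\Omega\supset H$.
The function $e^{4\pi it/b}$ is $\Gamma$-invariant, so $\Lambda_\Omega$ is $H$ or $\frac12H$.

The first case occurs exactly when there is a non-zero bounded invariant function of the form $e^{2\pi it/b}\varphi(\eta,w)$.
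Invariance means that $\varphi(g\eta,gw)=\prt(g)\varphi(\eta,w)$.
Then $\eta\mapsto\varphi(\eta,\cdot)\in L^2(\Omega)$ is equivariant for the Koopman representation twisted by $\prt$, and is constant by Theorem~\ref{T:BF}(c).
So $\Lambda_\Omega=H$ if and only if $\prt$ is an eigenvalue of $\Omega$.
The square of an eigenfunction is invariant, so we may take it to have values $\pm1$.
This gives the stated description of $Z_\Omega$.

Finally $s\equiv t$ modulo $H$, so the functions that generate $\cZ^+_\Omega$ are $\cZ^-_\Omega$-measurable.
The flip gives the opposite inclusion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:type}]
An ergodic action has type ${\rm III}_1$ when the Mackey range of its logarithmic Radon--Nikodym cocycle is a point, and type ${\rm III}_q$ when this range is $\bbR/(\log q)\bbZ$; see \cite[\S1.4]{Bow}.
Our logarithmic cocycle is $\delta\rho$, so Proposition~\ref{P:mackey} gives the type of $\bG\times\Omega$ for each ergodic $\Omega$.
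The stable ratio set is the intersection of the ratio sets of all such products; by \cite[Theorem 2.1]{Bow}, non-ergodic $\Omega$ impose nothing further.
Each of these sets contains $e^{\delta H}$.
When $a>0$, the action on $\Omega=\Gamma/\ker(\prt)$ gives no other finite positive value.
\end{proof}

\begin{remark}
The flip acts on $Z$ by $t\mapsto-t$.
So the time reversing map $X\to Z$ of \cite[Remark 7.1]{BF} is the usual factor map followed by a reflection.
\end{remark}

\section{The Bernoulli property via product structure}\label{sec:bernoulli}

By \eqref{e:Lambda}, the group $\Gamma$ acts on $\wt Y_\Omega=\dbG\times\Lambda\times\Omega$, preserving $m\times\lambda\times\omega$, and both $s$ and $t$ take values in $\Lambda$ there.
Let $Y_\Omega$ be the quotient.
Put $\tau=1$ if $a=0$ and $\tau=a$ if $a>0$, and let $T=\phi^\tau$ act on $Y_\Omega$.
If $a=0$, then $Y_\Omega=X_\Omega$.
If $a>0$, then $X_\Omega$ is the suspension of $T$ with constant roof $a$.
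In both cases $Y_\Omega$ is a probability space, whose measure we again call $\mu$.
We fix a relatively compact fundamental domain $\hat Y\subset\wt Y$.

\subsection{The remote past}\hfill{}\\
For $V\subset\bG$, let $\partial_rV$ be the set of points whose open $r$-ball meets both $V$ and its complement.
Call a Borel set $V$ \emph{thin} if $\nu(\partial_rV)=O(r)$.
Thin sets form an algebra.
A monotone function is differentiable almost everywhere, so around any point the balls of almost every radius are thin.
Therefore thin sets are dense in the measure algebra.

A \emph{box} is a measurable set $Q=U\times V\times I\times E$ in the coordinates $(\xi,\eta,s,w)$, where $U\times V$ is relatively compact in $\dbG$, $V$ is thin, and $I\subset\Lambda$ is bounded.
The function $P1_Q$ takes finitely many values, by Lemma~\ref{L:geom}(b).
Call a partition \emph{admissible} if it is generated by finitely many such functions.
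These functions span a dense subspace of $L^1(Y_\Omega)$, so some sequence of admissible partitions increases to the full $\sigma$-algebra.

\begin{lemma}\label{L:past}\hfill{}\\
Let $\alpha$ be admissible. There are measurable functions $p_n(\xi,s,w)$ such that, for almost every $x=(\xi,\eta,s,w)\in\wt Y_\Omega$, we have $\alpha(T^{-n}x)=p_n(\xi,s,w)$ for all large $n$.
\end{lemma}

\begin{proof}
We show that for almost every pair $x=(\xi,\eta,s,w)$, $x'=(\xi,\eta',s,w)$, and each box $Q$, the function $P1_Q$ agrees at $T^{-n}x$ and $T^{-n}x'$ for large $n$.
The lemma follows by fixing a typical $\eta'$ and putting $p_n(\xi,s,w)=\alpha(T^{-n}x')$.

If the two values differ, then for some $g$ exactly one of $gT^{-n}x$, $gT^{-n}x'$ lies in $Q$, say the first.
These points differ only in the second coordinate, so $g\eta\in V$ and $g\eta'\notin V$.
Also $\sigma(g,\xi)=n\tau+O(1)$, with a constant depending on $x$.
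By Lemma~\ref{L:geom}(a), $d_\partial(g\eta,g\eta')<r_n:=e^{-\kappa\tau n/2}$ if $n$ is large.
Hence $T^{-n}x$ projects into the image in $Y_\Omega$ of $U\times(V\cap\partial_{r_n}V)\times I\times E$.
This image has measure $O(r_n)$.
By the Borel--Cantelli lemma, for almost every $x$ this happens only for finitely many $n$, and likewise for $x'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:K}]
Let $A$ be in the tail of an admissible partition $\alpha$.
Up to a null set, $A=\{x:\alpha^-_0(x)\in A'\}$, where $A'$ is a Borel set of sequences that is invariant under changing finitely many terms.
By Lemma~\ref{L:past}, the lift of $A$ to $\wt Y_\Omega$ depends only on $(\xi,s,w)$.
By Theorem~\ref{T:RS}, the same is true of every set $A$ in the Pinsker algebra of $T$.

If $a=0$, this means that $A\in\cZ^-_\Omega$, which is trivial by Proposition~\ref{P:mackey}.
If $a>0$, then $\bigcup_{0\le u<a}\phi^uA$ belongs to $\cZ^-_\Omega$.
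When $a_\Omega=a$, it follows that $A$ is trivial, so $T$ is a K-automorphism.
When $a_\Omega=2a$, the Pinsker algebra has two atoms, the level sets of $e^{\pi it/a}\varphi(w)$ on $Y_\Omega$, and $T$ interchanges them.
The restriction of $T^2$ to one of them is then a K-automorphism, and $X_\Omega$ is its suspension with roof $2a$.
A constant roof suspension of a mixing automorphism is relatively mixing over its circle factor.
\end{proof}

\subsection{Matching the futures}\hfill{}\\
In the rest of the paper $\Omega$ is a point. We have just seen that $T$ is a K-automorphism of $Y$.

\begin{prop}\label{P:VWB}
Every admissible partition $\alpha$ of $Y$ is very weak Bernoulli.
\end{prop}

\begin{proof}
We find a random variable $\Xi$ which almost determines the future in the sense of $\bar d$, and is almost independent of the remote past.
Identify $Y$ with $\hat Y$, and fix $\epsilon>0$.

For the atoms $A$ of $\alpha$ choose functions $f_A=P\varphi_A$, with $\varphi_A\in C_c(\dbG\times\Lambda)$ in the coordinates $(\xi,\eta,t)$, so that $\sum_A\|f_A-1_A\|_1<\epsilon$.
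By Lemma~\ref{L:geom}(b), there is $\epsilon_1>0$ such that $|f_A\circ\phi^r-f_A|<1/10$ for all $A$ and all $r\in\Lambda$ with $|r|\le\epsilon_1$.

In the coordinates $(\xi,\eta,s)$, the set $\hat Y$ lies in $\bG\times\bG\times I$ with $I$ bounded.
Let $\beta$ be a product of finite partitions of these three factors.
Let $\mu'$ be the probability measure whose density with respect to $\nu\times\nu\times\lambda$ is the conditional expectation, given $\beta$, of the density $1_{\hat Y}e^{\delta F}$ of $\mu$.
By martingale convergence we can choose $\beta$ so that:
\begin{itemize}
\item $\mu$ and $\mu'$ are within $\epsilon$ in total variation;
\item there is a $\beta$-measurable, $\Lambda$-valued function $t_\beta$ with $\mu(|t-t_\beta|>\epsilon_1)<\epsilon$.
\end{itemize}
Put $\Xi(x)=(\beta(x),\eta)$.

\emph{The future.}
Fix $\xi_0\in\bG$. The point $x^*=(\xi_0,\eta,t_\beta)$, written in the coordinates $(\xi,\eta,t)$, is a function of $\Xi$.
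Let $q_i(\Xi)$ be an atom $A$ which maximizes $f_A(T^ix^*)$.
If $|t-t_\beta|\le\epsilon_1$, then Lemma~\ref{L:Hopf}(a) gives $|f_A(T^ix)-f_A(T^ix^*)|<1/5$ for all $A$ and all large $i$.
Off a set of measure $4\epsilon$ we have $\sum_A|f_A-1_A|(T^ix)<1/4$.
Where both inequalities hold, $q_i(\Xi)=\alpha(T^ix)$. Thus
\begin{equation}\label{e:future}
\limsup_{i\to\infty}\ \mu\big(\alpha(T^ix)\ne q_i(\Xi)\big)\le5\epsilon.
\end{equation}

\emph{The past.}
Let $p^N=(p_n(\xi,s))_{n\ge N}$.
By Lemma~\ref{L:past}, $\mu(p^N\ne\alpha_N^-)\to0$.
Under $\mu'$, the variables $(\xi,s)$ and $\eta$ are conditionally independent given $\beta$, so $\dep_{\mu'}(p^N,\Xi)=\dep_{\mu'}(p^N,\beta)$.
Passing from $\mu'$ to $\mu$ and from $p^N$ to $\alpha_N^-$ on both sides, we get
\[
\dep_\mu(\alpha_N^-,\Xi)\le\dep_\mu(\alpha_N^-,\beta)+6\epsilon+o(1).
\]
Since $\beta$ is finite and $\alpha$ has trivial tail, $\dep_\mu(\alpha_N^-,\beta)\to0$ by reverse martingale convergence.
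Fix $N$ with $\dep_\mu(\alpha_N^-,\Xi)<7\epsilon$.

Now compare $\alpha_n^+$ with the word $(q_i(\Xi))_{0\le i<n}$, both conditionally on $\alpha_N^-$ and unconditionally.
By \eqref{e:future} and the triangle inequality,
\[
\limsup_{n\to\infty}\ \mathbb E\ \bar d\big(\law(\alpha_n^+\mid\alpha_N^-),\law(\alpha_n^+)\big)\le5\epsilon+7\epsilon+5\epsilon.\qedhere
\]
\end{proof}

\subsection{Entropy}

\begin{lemma}\label{L:entropy}
The entropy of $T$ on $Y$ is $\delta\tau$.
\end{lemma}

\begin{proof}
For $x\in\hat Y$ and $k\in\bbZ$, define $\gamma_k(x)\in\Gamma$ by $\gamma_k(x)\phi^{k\tau}x\in\hat Y$.
This is a cocycle over $T$, and $\sigma(\gamma_k,\eta)=k\tau+O(1)$.
For $k>0$, Lemma~\ref{L:geom}(a) shows that
\[
|\gamma_k|,\qquad \gp{\gamma_k^{-1}o}{\eta},\qquad\gp{\gamma_{-k}^{-1}o}{\xi}
\]
are all $k\tau+O(1)$.
By \eqref{e:growth}, $\gamma_k$ takes $O(e^{\delta k\tau})$ values, each on a set of measure $O(e^{-\delta k\tau})$.
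As $\gamma_k$ is determined by $\gamma_1\circ T^i$ for $0\le i<k$, we get $h(T)\ge h(T,\gamma_1)\ge\delta\tau$.

For the upper bound let $S=T^k$, and let $\mathcal G$ be the $S$-invariant $\sigma$-algebra generated by $\gamma_k$.
It determines all the $\gamma_{jk}$, hence $\xi$ and $\eta$, and hence also the differences
\[
t(S^jx)-t(x)=jk\tau-\rho(\gamma_{jk}(x),\eta).
\]
Let $\theta$ be a finite partition of $\hat Y$ according to intervals of values of $t$.
Given $\mathcal G$, the $\theta$-name of length $n$ under $S$ is a step function of $t(x)$ with $O(n)$ steps.
So $\theta$ has zero entropy relative to $\mathcal G$, and
\[
h(S,\gamma_k\vee\theta)=h(S,\gamma_k)\le\delta k\tau+O(1).
\]
As $\theta$ is refined, these partitions generate under $S$.
Therefore $kh(T)\le\delta k\tau+O(1)$ for all $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Bernoulli}]
The factor $Z$ is described by Proposition~\ref{P:mackey}.
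By Proposition~\ref{P:VWB}, Lemma~\ref{L:entropy} and Theorem~\ref{T:Orn}(a), $T$ is Bernoulli of entropy $\delta\tau$.
If $a=0$, then $X\cong B_\delta$ by Theorem~\ref{T:Orn}(c).
If $a>0$, then $T$ is isomorphic to the time-$a$ map of $B_\delta$.
The suspension of that map with roof $a$ is isomorphic to $B_\delta\times\bbR/a\bbZ$, compatibly with the maps to the circle.
Finally, $\delta$ is the entropy of $X$, and $a$ is determined by its eigenvalues.
\end{proof}

\section{Closed geodesics via mixing}\label{sec:closed}

In this section $J$ is one of the half-lines $(-\infty,0]$ and $(-\infty,0)$, and
\[
\Theta=\Theta_J=\int_Je^{\delta u}\dd\lambda(u).
\]
The parameter $L$ tends to infinity \emph{in $\Lambda$}.
Summing over elements of infinite order, define measures on $\dbG$ by
\[
\cE_L=e^{-\delta L}\sum_{g\,:\ \ell(g)-L\in J}{\rm Dirac}_{z_g}.
\]

\begin{theorem}[Equidistribution]\label{T:equi}\hfill{}\\
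For every $\psi\in C_c(\dbG)$ we have $\cE_L(\psi)\to\Theta\int\psi\dd m$.
\end{theorem}

We prove this in \S\S\ref{sub:length}--\ref{sub:equi}, and deduce Theorem~\ref{T:PGT} in \S\ref{sub:classes}.

\subsection{A length inequality}\label{sub:length}\hfill{}\\
Let $U,V\subset\bG$ be non-empty open sets with disjoint closures, and let $W=U\times V$.
Implicit constants may depend on $W$.
Let $\cS$ be the set of elements $g$ of infinite order with $g^{-1}U\subset U$ and $gV\subset V$.
For $g\in\cS$ we have $z_g\in g^{-1}\overline U\times g\overline V$, by north--south dynamics.

Suppose that $z=(\xi,\eta)$ and $gz$ lie in $\overline W$, and that $\sigma(g,\eta)\le0$.
Applying Lemma~\ref{L:geom}(a) to $g$ at $z$, and to $g^{-1}$ at $gz$, we find that
\begin{equation}\label{e:small}
g^{-1}\overline U\ \text{ and }\ g\overline V\ \text{ have diameter }O(e^{-\kappa|g|}).
\end{equation}
If in addition $(\xi,g\eta)$ lies in a given compact subset of $W$, and $|g|$ is large, then $g\in\cS$.
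Indeed, both inclusions then hold, and $gV\ne V$ shows that $g$ has infinite order.
In particular, by Lemma~\ref{L:geom}(d), all but finitely many $g$ with $z_g$ in a given compact subset of $W$ belong to $\cS$.

For a base point $p=(\xi_0,\eta_0)\in W$, for $y=(\xi,\eta)\in W$ and for $g\in\Gamma$, put
\[
G_p(y)=[\xi,\xi_0;\eta,\eta_0],\qquad
\|g\|_p=F(\xi_0,\eta_0)-F(\xi_0,g\eta_0)-\rho(g,\eta_0).
\]
Let $G^+(p)$ and $G^-(p)$ be the essential supremum and infimum of $G_p$ on $W$.
These are bounded measurable functions of $p$.
By \eqref{e:Lambda}, the numbers $G^\pm(p)$ and $\|g\|_p$ lie in $\Lambda$.

\begin{lemma}\label{L:length}\hfill{}\\
For almost every $p\in W$ and every $g\in\cS$,
\[
\|g\|_p-G^+(p)\ \le\ \ell(g)\ \le\ \|g\|_p-G^-(p).
\]
\end{lemma}

\begin{proof}
Let $\xi_1=g^{-1}\xi_0\in U$. We claim that, for almost every $p$,
\begin{equation}\label{e:slice}
G^-(p)\le G_p(\xi_1,\eta)\le G^+(p)\qquad\text{for almost every }\eta\in V.
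\end{equation}
This needs an argument, because $\xi_1$ depends on $p$.
Fix a typical $\eta_0$, and put $f_\xi=F(\xi,\cdot)-F(\xi,\eta_0)\in L^1(V,\nu)$, so that $G_p(\xi,\cdot)=f_\xi-f_{\xi_0}$.
Let $\mathcal K\subset L^1(V,\nu)$ be the essential range of the map $\xi\mapsto f_\xi$ on $U$.
It does not depend on $\xi_0$.
The set
\[
\{f\in L^1(V,\nu):\ G^-(p)\le f-f_{\xi_0}\le G^+(p)\ \text{ a.e.}\}
\]
is closed and contains almost every $f_\xi$, so it contains $\mathcal K$.
By separability, $f_\xi\in\mathcal K$ for almost every $\xi$.
Since $g$ is non-singular, $f_{\xi_1}\in\mathcal K$ for almost every $\xi_0$.
This proves \eqref{e:slice}.

Equation \eqref{e:F} gives $\rho(g,\eta)+F(\xi_0,g\eta)=F(\xi_1,\eta)-\rho(g,\xi_1)$.
Subtracting the same identity at $\eta_0$ and rearranging, we obtain
\[
\rho(g,\eta)+F(\xi_0,g\eta)-F(\xi_0,\eta)=G_p(\xi_1,\eta)-\|g\|_p .
\]
Take a typical $\eta\in V$, and sum this over the points $\eta,g\eta,\dots,g^{n-1}\eta$ of $V$.
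The left hand sides add up to $\rho(g^n,\eta)+O(1)$.
Divide by $n$, and use \eqref{e:drift} and \eqref{e:slice}.
\end{proof}

Together with Lemma~\ref{L:geom}(d), this gives $\|g\|_p=|g|+O(1)$ for $g\in\cS$.

\subsection{Counting with a base point}\hfill{}\\
Unlike $\ell(g)$, the quantity $\|g\|_p$ can be counted directly by mixing.

\begin{lemma}\label{L:count}\hfill{}\\
Let $\psi\in C_c(W)$ and $\varphi\in L^\infty(W)$ be non-negative, and let $v:W\to\Lambda$ be bounded and measurable. Then
\begin{multline*}
e^{-\delta L}\sum_{g\in\cS}\psi(z_g)\int_W\varphi(p)\,1_J\big(\|g\|_p-v(p)-L\big)\dd m(p)\\
\longrightarrow\ \Theta\int_W\int_W\varphi(p)\,\psi(y)\,e^{\delta(v(p)-G_p(y))}\dd m(p)\dd m(y).
\end{multline*}
\end{lemma}

\begin{proof}
By \eqref{e:growth}, the terms with $\|g\|_p\le L-r$ contribute $O(e^{-\delta r})$.
The argument of $1_J$ lies in $\Lambda$, and the restriction of $1_J$ to $\Lambda$ is continuous $\lambda$-almost everywhere.
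So it suffices to prove the statement with $1_J$ replaced by $\chi\in C_c(\Lambda)$, and $\Theta$ replaced by $\int\chi_1\dd\lambda$, where $\chi_1(u)=e^{\delta u}\chi(u)$.
We extend $\chi_1$ to an element of $C_c(\bbR)$.

\emph{Step 1: mixing.}
Let $\cM_L$ be the sum, over $g\in\Gamma$, of the images of $m|_{W\cap g^{-1}W}$ under the maps
\[
z=(\xi,\eta_0)\ \longmapsto\ (z,z',u)=\big(z,\ gz,\ -\rho(g,\eta_0)-L\big).
\]
Let $\psi_1,\psi_2$ be bounded functions on $W$, extended by zero, and let $\theta_1,\theta_2\in C_c(\Lambda)$.
Put $\theta(u)=\int\theta_1(t)\theta_2(t+u)\dd\lambda(t)$. Unfolding gives
\[
\int_YP(\psi_1\otimes\theta_1)\cdot P(\psi_2\otimes\theta_2)\circ\phi^{-L}\dd\mu
=\int\psi_1(z)\psi_2(z')\theta(u)\dd\cM_L .
\]
The action of $\Lambda$ on $Y$ is mixing, by Theorem~\ref{T:K}.
Hence $\cM_L$ converges vaguely on $\overline W\times\overline W\times\Lambda$ to $\cM=m|_W\times m|_W\times\lambda$.

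\emph{Step 2: a change of variables.}
Write
\[
z=(\xi,\eta_0),\qquad z'=(\xi_0,\eta),\qquad p=(\xi_0,\eta_0),\qquad y=(\xi,\eta).
\]
On the piece of $\cM_L$ belonging to $g$, we have $\xi=g^{-1}\xi_0$ and $\eta=g\eta_0$.
By \eqref{e:F}, $F(z)-\rho(g,\xi)=F(p)-\|g\|_p$. Therefore, on this piece,
\begin{equation}\label{e:change}
\dd m(z)=e^{-\delta\|g\|_p}\dd m(p),\qquad \|g\|_p-L=u+F(p)-F(z').
\end{equation}
If $g\in\cS$, then $W\cap g^{-1}W=g^{-1}U\times V$, and $p$ ranges over all of $W$. Consider
\[
I_L=\int\psi(y)\,\varphi(p)\,e^{\delta v(p)}\,\chi_1\big(u+F(p)-F(z')-v(p)\big)\dd\cM_L .
\]
Only bounded values of $u$ contribute.
So a contributing $g$ has $\sigma(g,\eta_0)=-L+O(1)$ and $|g|=L+O(1)$.
Since $y\in\supp\psi$, it belongs to $\cS$ once $L$ is large, as noted after \eqref{e:small}.
By \eqref{e:change},
\[
I_L=e^{-\delta L}\sum_{g\in\cS}\int_W\psi(g^{-1}\xi_0,g\eta_0)\,\varphi(p)\,\chi\big(\|g\|_p-v(p)-L\big)\dd m(p).
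\]
There are $O(e^{\delta L})$ elements $g$ for which the last factor is not essentially zero.
For each of them, $(g^{-1}\xi_0,g\eta_0)$ is within $O(e^{-\kappa L})$ of $z_g$, by \eqref{e:small}.
Thus $I_L$ differs by $o(1)$ from the expression that we have to evaluate.

\emph{Step 3: the limit.}
Restrict $u$ to a bounded set.
Then the distributions of $z'$ and of $p$ under $\cM_L$ are bounded by a constant multiple of $m|_W$, uniformly in $L$.
For $z'$ this is Lemma~\ref{L:geom}(b).
For $p$ it follows from \eqref{e:change}, as there are $O(e^{\delta L})$ pieces, each of density $O(e^{-\delta L})$.
The same bounds hold for $\cM$.

We may therefore approximate $F$, $\varphi$ and $v$ in $L^1(W,m)$ by uniformly bounded continuous functions on $\overline W$, with an error in $I_L$ that is small uniformly in $L$.
By Step 1, $I_L$ converges to the same integral taken against $\cM$.
In that integral the shift $F(p)-F(z')-v(p)$ lies in $\Lambda$, so integration in $u$ gives $\int\chi_1\dd\lambda$.
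It remains to note that
\[
\dd m(z)\dd m(z')=e^{-\delta G_p(y)}\dd m(p)\dd m(y).\qedhere
\]
\end{proof}

\subsection{Removing the error by ergodicity}\label{sub:equi}

\begin{proof}[Proof of Theorem~\ref{T:equi}]
The measures $\cE_L$ are $\Gamma$-invariant, since $z_{kgk^{-1}}=kz_g$.
They are uniformly bounded on compact sets, by Lemma~\ref{L:geom}(d) and \eqref{e:growth}.
Let $\cE$ be a vague limit point.

Take $W$, $\psi$ and $\varphi$ as above.
The function $1_J$ is non-increasing, so Lemma~\ref{L:length} gives, for $g\in\cS$,
\[
1_J\big(\|g\|_p-G^-(p)-L\big)\le1_J\big(\ell(g)-L\big)\le1_J\big(\|g\|_p-G^+(p)-L\big).
\]
Multiply by $e^{-\delta L}\psi(z_g)\varphi(p)$, sum over $g$ and integrate over $p$.
Only finitely many $g\notin\cS$ have $\psi(z_g)\ne0$.
By Lemma~\ref{L:count} with $v=G^\pm$, the number $\cE(\psi)\int\varphi\dd m$ lies between the two numbers
\[
\Theta\int_W\int_W\varphi(p)\,\psi(y)\,e^{\delta(G^\pm(p)-G_p(y))}\dd m(p)\dd m(y).
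\]
In particular $\cE\ll m$ on each $W$, and hence on $\dbG$.
By double ergodicity, $\cE=cm$ for a constant $c$.
As $\varphi$ and $\psi$ are arbitrary,
\[
\Theta\,e^{\delta(G^-(p)-G_p(y))}\ \le\ c\ \le\ \Theta\,e^{\delta(G^+(p)-G_p(y))}
\]
for almost every $(p,y)\in W\times W$.
Fix a typical $p$.
Choosing $y$ with $G_p(y)$ close to its essential supremum gives $c\le\Theta$.
Choosing $y$ with $G_p(y)$ close to its essential infimum gives $c\ge\Theta$.
\end{proof}

\subsection{From elements to conjugacy classes}\label{sub:classes}\hfill{}\\
For $g$ of infinite order, let $i(g)$ be the index of $\langle g\rangle$ in the centralizer $C_\Gamma(g)$, which is finite.
For $\psi\in C_c(\dbG)$ put
\[
\bar\psi(g)=\frac1{\ell(g)}\sum_{k\in\Gamma/\langle g\rangle}\psi(kz_g).
\]
By \eqref{e:almost} and Lemma~\ref{L:geom}(d), $\sigma(kg^{-n},g^+)=\sigma(k,g^+)+n\ell(g)+O(1)$.
So the sum is finite, by Lemma~\ref{L:geom}(b), and
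\begin{equation}\label{e:average}
\bar\psi(g)=\lim_{N\to\infty}\frac1N\sum_{k\,:\ \sigma(k,g^+)\in[0,N]}\psi(kz_g).
\end{equation}
Let $\sum'$ denote summation over the closed geodesics $[g]$ with $\ell(g)-L\in J$.
Grouping the elements in $\cE_L$ into conjugacy classes, we can restate Theorem~\ref{T:equi} as
\begin{equation}\label{e:classes}
e^{-\delta L}{\sum}'\ \frac{\ell(g)}{i(g)}\,\bar\psi(g)\ \longrightarrow\ \Theta\int\psi\dd m .
\end{equation}

Given $g$, use Lemma~\ref{L:geom}(c) to choose elements $k_u$, measurably in $u\in\bbR$, with $k_uz_g\in K_0$ and $|\sigma(k_u,g^+)-u|\le C_0$.
Each $k$ is chosen for a set of $u$ of measure at most $2C_0$.
So \eqref{e:average} gives, for non-negative $f\in C_c(\dbG)$,
\begin{equation}\label{e:sample}
\limsup_{N\to\infty}\frac1N\int_0^Nf(k_uz_g)\dd u\le2C_0\,\bar f(g).
\end{equation}

\begin{lemma}\label{L:weighted}
We have $e^{-\delta L}\sum'\ell(g)/i(g)\to\Theta$.
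\end{lemma}

\begin{proof}
Fix a non-negative $\psi\in C_c(\dbG)$ with $\psi\ge1$ on $K_0$, and let $c=\int\psi\dd m>0$.
For $R\ge1$ choose a continuous $\chi_R$ with $1_{[0,R]}\le\chi_R\le1_{[-1,R+1]}$, and put
\[
A_R(z)=\frac1R\sum_{k\in\Gamma}\chi_R(\sigma(k,\eta))\,\psi(kz),\qquad z=(\xi,\eta).
\]
By Lemma~\ref{L:geom}(a),(b), these functions are continuous and uniformly bounded.
Up to $O(1/R)$, $A_R(z)$ is the average of $P(\psi\otimes1_{[0,1]})$ over the orbit segment $\{z\}\times[0,R]$.
So $A_R\to c$ almost everywhere, by Birkhoff's theorem; this is \cite[Theorem 1.5]{BF}.

By \eqref{e:almost} and Lemma~\ref{L:geom}(b),
\[
A_R(k_uz_g)=\frac1R\sum_k\chi_R\big(\sigma(k,g^+)-u\big)\psi(kz_g)+O(1/R),
\]
uniformly in $g$ and $u$.
Average this over $u\in[0,N]$ and let $N\to\infty$.
By \eqref{e:average}, the right hand side gives $\bar\psi(g)+O(1/R)$.
Hence \eqref{e:sample} yields
\[
|\bar\psi(g)-c|\le2C_0\,\bar f_R(g),\qquad\text{where}\qquad f_R=\psi\cdot\big(|A_R-c|+C/R\big)
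\]
and $C$ is independent of $g$ and $R$.
We have $f_R\in C_c(\dbG)$ and $\int f_R\dd m\to0$.
Apply \eqref{e:classes} to $\psi$ and to $f_R$, and let $R\to\infty$.
\end{proof}

\begin{lemma}\label{L:torsion}
The classes with $i(g)>1$ contribute $o(e^{\delta L})$ to $\sum'\ell(g)$.
\end{lemma}

\begin{proof}
The group $C_\Gamma(g)$ fixes $z_g$ and is virtually cyclic with infinite center.
It therefore maps onto $\bbZ$ with a finite kernel $N_g$, and we may arrange that $g$ maps to some $n_g\ge1$.
Then $i(g)=n_g\cdot\#N_g$.

If $k$ has finite order and fixes $(\xi,\eta)\in K_0$, then $\sigma(k,\eta)=O(1)$ by \eqref{e:almost}, and so $|k|=O(1)$ by Lemma~\ref{L:geom}(a).
Thus there is a finite set $\Sigma\subset\Gamma$ which contains $N_g$ whenever $z_g\in K_0$.
Every class has a representative with $z_g\in K_0$.
By Lemma~\ref{L:geom}(d) and \eqref{e:growth}, it follows that
\begin{equation}\label{e:crude}
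\#\cC(r)=O(e^{\delta r}).
\end{equation}
In particular, the lengths of closed geodesics are bounded away from zero.

Suppose that $n_g\ge2$, and take a representative with $z_g\in K_0$.
Write $g=kh^{n_g}$, with $k\in N_g\subset\Sigma$ and $h\in C_\Gamma(g)$.
The element $k$ has finite order and commutes with $h$, so $z_h=z_g$ and $\ell(h)=\ell(g)/n_g\le L/2$.
Hence $|h|\le L/2+O(1)$ and $n_g=O(L)$.
There are $O(Le^{\delta L/2})$ such classes, which is negligible.

Suppose that $n_g=1$ and $N_g$ is non-trivial.
Then $i(g)\le\#\Sigma$, and all the points $k_uz_g$ lie in the set $E$ of points of $K_0$ that are fixed by a non-trivial element of $\Sigma$.
This set is compact, and is null by Theorem~\ref{T:BF}(d).
Take $f\in C_c(\dbG)$ with $f\ge1_E$.
By \eqref{e:sample}, $2C_0\bar f(g)\ge1$, so
\[
\ell(g)\le2C_0\,\#\Sigma\cdot\frac{\ell(g)}{i(g)}\bar f(g).
\]
We conclude by \eqref{e:classes}, since $\int f\dd m$ can be made arbitrarily small.
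\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:PGT}]
The last two lemmas give $\sum'\ell(g)\sim\Theta e^{\delta L}$.
For each $\epsilon>0$, the classes with $\ell(g)\le(1-\epsilon)L$ are negligible, by \eqref{e:crude}. Therefore
\begin{equation}\label{e:final}
\#\{[g]:\ell(g)-L\in J\}\sim\Theta_J\,\frac{e^{\delta L}}{L}\qquad(L\to\infty,\ L\in\Lambda).
\end{equation}
If $a=0$, then $\Theta_J=1/\delta$, and (a) follows.

If $a>0$, then $\Theta_J=a/(1-e^{-\delta a})$ for the closed half-line, and it is $e^{-\delta a}$ times this for the open one.
Subtracting the two cases of \eqref{e:final} at $L=na$ gives $\#\{[g]:\ell(g)=na\}\sim e^{\delta an}/n$.
Comparing the open half-line at $(n+1)a$ with the closed one at $na$ gives
\[
\#\{[g]:na<\ell(g)<(n+1)a\}=o(e^{\delta an}/n).
\]
This yields the formula for $\#\cC(L)$ for all real $L$ and, after summation over $n$, the statement about density.
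Proper powers have $i(g)>1$, so they are negligible.
\end{proof}

\section{The criterion and an example}\label{sec:last}

\begin{proof}[Proof of Corollary~\ref{C:criterion}]
By Theorems \ref{T:Bernoulli}, \ref{T:K}, \ref{T:PGT} and Corollary~\ref{C:type}, each of (a)--(e) is equivalent to $a=0$.
If $a=0$, the two cases of \eqref{e:final} show that $o(e^{\delta L}/L)$ closed geodesics have length exactly $L$.
Summation over $L\in c\bbZ$ gives (f).

If $a>0$, then the density for $c=a$ is one, by Theorem~\ref{T:PGT}(b).
Moreover, the classes of length $na$ form a proportion of $\cC(na)$ which is bounded below for large $n$.
So if the density for $c$ is one, then $na\in c\bbZ$ for all large $n$, and $a\in c\bbZ$.

For a word metric, all translation lengths lie in $\frac1N\bbZ$ for some integer $N$ \cite[Theorem III.$\Gamma$.3.17]{BH}.
So (f) fails, and $a\in\frac1N\bbZ$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:example}]
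Let $\Gamma$ be free on $x,y$, and let $\theta>0$ be irrational.
For a reduced word $g=x^{n_1}y^{m_1}\cdots x^{n_k}y^{m_k}$, where only $n_1$ and $m_k$ may vanish, put
\[
|g|=\sum_i\big\lceil\theta|n_i|\big\rceil+\sum_i|m_i| .
\]
This is the free product of two proper, symmetric, subadditive length functions on $\bbZ$.
So $d(g,h)=|g^{-1}h|$ is a proper left-invariant metric.

If there is no cancellation in the product $gh$, then $|g|\le|gh|$ and $0\le|g|+|h|-|gh|\le1$.
It follows that the Gromov product of two words is, up to $O(1)$, the length of their common prefix.
Hence $d$ is hyperbolic.
It also follows that geodesics of the Cayley tree become uniform rough geodesics after reparametrization.
Thus $(\Gamma,d)$ is as in Setup~\ref{setup}.

We have $\ell(x)=\theta$ and $\ell(y)=1$, and these generate a dense subgroup of $\bbR$.
On the other hand, an element which is not conjugate to a power of $x$ is conjugate to a cyclically reduced word $g$ that begins with $y^{\pm1}$.
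Then $|g^n|=n|g|$ for $n\ge1$, so $\ell(g)$ is an integer.
Therefore all but $O(L)$ classes in $\cC(L)$ have integer length.
By Corollary~\ref{C:criterion}, the flow is not weakly mixing.
\end{proof}

\end{document}
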